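\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\opdiv}{\operatorname{div}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{Planar steady Navier-Stokes flows past an obstacle\\ under vanishing suction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}\
We construct steady Navier-Stokes flows past a planar obstacle of arbitrary shape, with prescribed nonzero velocity at infinity, at every Reynolds number ${\rm Re}\ge1$, under a wall suction that may tend to zero as ${\rm Re}\to\infty$. For analytic obstacles, a suction speed of order $({\rm Re}^{-1}\log{\rm Re})^{1/2}$ suffices, which is Prandtl's scale up to the logarithm. The boundary layer stays attached, and the flows approach the potential flows of d'Alembert. No symmetry is assumed. The proof combines the confinement of vorticity by suction, as used by Higaki (2024), with a coercivity estimate for the suction layer that holds however large the ratio of slip to suction is.

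\tableofcontents

%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%

Let $\Omega\subset\R^2$ be the exterior of a smooth Jordan curve. The subject of this paper is the problem
\begin{equation}\tag{NS}\label{NS}
\left\{
\begin{array}{ll}
-\nu\Delta u+u\cdot\nabla u+\nabla p=0&\mbox{in}\ \Omega\\
\opdiv u=0&\mbox{in}\ \Omega\\
u=-\ep\sigma n&\mbox{on}\ \partial\Omega\\
u(x)\to{\bf e}_1&\mbox{as}\ |x|\to\infty
\end{array}\right.
\end{equation}
for a velocity $u$ and a pressure $p$. Here $1/\nu$ is the Reynolds number, $n$ is the unit normal pointing into the fluid, $\sigma>0$ is a fixed smooth function on $\partial\Omega$, and $\ep\ge0$. Thus a uniform stream meets a porous body, which absorbs fluid at the speed $\ep\sigma$ and allows no tangential slip.

For $\ep=0$ this is the problem of Leray \cite{Ler}, which appears in Yudovich's list \cite{Yud}. A finite Dirichlet integral does not control the limit at infinity in the plane, and solutions attaining the limit are known only at small Reynolds numbers; see Finn-Smith \cite{FS}, Korobkov-Ren \cite{KR}, and \cite{KRs,KZ} for the present status. Large speeds at infinity are reached in \cite{GKR} when the obstacle is replaced by a given force. For small $\nu$, a further obstruction is that the boundary layer separates, so that the potential flow is not expected to approximate any solution.

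In the paper that introduced boundary layers, Prandtl \cite{Pra} proposed suction as the remedy for separation. Boundary layer theory predicts that $\ep$ of order $\sqrt\nu$ keeps the layer attached and restores the potential flow; see \cite{SG} and the experiments \cite{PT}. It has been an open problem to obtain such flows from the Navier-Stokes system. The closest rigorous results fall into two groups.
\begin{itemize}
\item
For impermeable walls, steady Prandtl expansions are justified along plates and in the half-plane \cite{GN,GM,GI,GZ,IM}, and outside a rotating disk in a fluid at rest at infinity \cite{PZ}. These settings contain no closed body in a stream, and hence no rear stagnation point.

\item
For walls with suction independent of $\nu$, the unsteady inviscid limit is treated by Temam-Wang \cite{TW}. The steady limit was recently obtained by Mazzucato-Wang-Wang-Wang-Wei \cite{MW} in the half-plane. Their hypothesis requires the outer flow to move towards the wall everywhere, at more than twice the slip velocity. In \eqref{NS} the slip is of order one, and the outer flow leaves the wall behind the body.
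\end{itemize}

Our purpose is to solve \eqref{NS} for $\ep$ down to Prandtl's scale, up to a logarithm. The starting point is the idea of Higaki \cite{Hig24}, which goes back to \cite{HW,Hig23}: one perturbs around an irrotational suction flow, lets its transport localize the vorticity, and recovers the velocity from the streamfunction. In \cite{Hig24,Hig23} this mechanism acts at spatial infinity and gives algebraic decay. Here the suction prevails only within a distance of order $\ep$ from the wall. However, the vorticity drops across this collar by a factor $e^{-c\ep^2/\nu}$. Once this factor is a high power of $\nu$, it compensates for all the losses in the Oseen theory of the far field.

To state the result, we fix one of the following two settings:
\begin{enumerate}
\item[(A)] $\partial\Omega$ and $\sigma$ are real analytic, and $\ep_*(\nu)=\sqrt{\nu\log(e/\nu)}$;
\item[(S)] $\partial\Omega$ and $\sigma$ are smooth, and $\ep_*(\nu)=\nu^\theta$ with an arbitrary $\theta\in(0,\frac12)$.
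\end{enumerate}
Let $u_\Gamma$ be the potential flow in $\Omega$ that is tangent to $\partial\Omega$, tends to ${\bf e}_1$, and has circulation $\Gamma$. Let $c_0$ be the logarithmic capacity of the obstacle and $d(x)$ the distance to $\partial\Omega$. We extend $\sigma$ to $\Omega$ by its value at a nearest boundary point. The force on the body, including the absorbed momentum, is
$$
\mathcal F=\int_{\partial\Omega}\big(\nu(\nabla u+\nabla u^{\sf T})-pI-u\otimes u\big)n\dd l.
$$

\begin{theorem}\label{thm.main}
For each $N\ge1$ there is $K\ge1$ such that, whenever
$$
0<\nu\le1\qquad\text{and}\qquad\ep\ge K\ep_*(\nu),
$$
the problem \eqref{NS} has a solution, smooth up to the boundary, with $\nabla u\in L^2(\Omega)$. If in addition $\ep\le1$, then there is $\Gamma$ with $|\Gamma|\le4\pi c_0+C(\ep+\nu\ep^{-2})$ such that
\begin{align}
\big|u-(1-e^{-\ep\sigma d/\nu})u_\Gamma\big|&\le C\Big(\ep+\frac{\nu}{\ep^2}\Big)\quad\text{in }\Omega,\label{main1}\\
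|\rot u|&\le C\Big(\frac{\ep}{\nu}e^{-\ep d/(C\nu)}+\nu^N\Big)\quad\text{in }\Omega,\label{main2}\\
\Big|\mathcal F-\Big(\ep\int_{\partial\Omega}\sigma\dd l,\,-\Gamma\Big)\Big|&\le C\nu^N.\label{main3}
\end{align}
If $\Omega$ and $\sigma$ are symmetric about the $x_1$-axis, one can take $\Gamma=0$. The constants $K,C$ depend only on $\Omega,\sigma,N$, and on $\theta$ in the setting {\rm(S)}.
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item
Take $\ep=K\ep_*(\nu)$ and let $\nu\to0$. The boundary data and the drag tend to zero, while $u-u_\Gamma\to0$ uniformly away from the wall. For a circular cylinder with uniform suction, the limit is d'Alembert's flow. We know of no earlier existence theorem for \eqref{NS} as $\nu\to0$, even with a small fixed $\ep$.

\item
The theorem does not cover $\ep=0$, so Leray's problem itself remains open. Nor does it cover $\ep=K\sqrt\nu$. Heuristically, vorticity of size about $\nu^{-1/2}e^{-c\ep^2/\nu}$ reaches the stagnation point behind the body, which suggests that the logarithm is needed for \eqref{main2}. We do not prove this, and we make no claim of uniqueness or stability.

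\item
Without symmetry, $\Gamma$ is an unknown of the problem, and no order of the boundary layer expansion determines it. A similar indeterminacy is studied formally in \cite{BCR} for a rotating cylinder. We find $\Gamma$ by the maximum principle for the vorticity and the intermediate value theorem.
\end{enumerate}
\end{remark}

The main step of the proof is an estimate of the linearized problem with only a polynomial loss in $\nu$. The usual energy method would require the slip to be smaller than a multiple of $\ep$. We instead test the vorticity equation with $\psi/\chi$, where $\psi$ is the streamfunction of the perturbation. Quotients by the tangential velocity are central in \cite{GN,GI,GZ,IM}, but on a closed body that velocity changes sign. We show that it factors as $A\chi$, where $A$ is uniformly Lipschitz and $\chi$ is a positive profile, and we divide by $\chi$ alone. The large convective terms then cancel, and viscosity and suction together give a coercive form, also at the stagnation points. The confinement of vorticity is then proved for a corrected unknown, of the kind introduced for the Prandtl equation in \cite{AWXY,MaWo}.

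Section \ref{sec.pre} fixes the coordinates and the function spaces. An approximate solution is built in Section \ref{sec.app}, and the linearization around it is studied in Section \ref{sec.LP}. Section \ref{sec.pr} proves Theorem \ref{thm.main}. Appendix \ref{app} contains the Hardy inequalities and the Oseen estimate.

\smallskip\noindent{\bf Notation.}\
Constants in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on $\Omega,\sigma,N,\theta$, but not on $K$ or on the parameters $\nu,\ep,U,\Gamma$ below. We set $v^\perp=(-v_2,v_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\rot v=\partial_1v_2-\partial_2v_1$. We fix a smooth $k:[0,\infty)\to[0,1]$ with $k=1$ on $[0,1]$ and $k=0$ on $[2,\infty)$. The origin is placed inside the obstacle, on the axis of symmetry in the symmetric case.

%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec.pre}
%%%%%%%%%%%%%%%%%%%%

\subsection{Parameters}

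If $\ep>1$, we divide $u$ by $\ep$. The suction parameter becomes $1$, the viscosity becomes $\nu/\ep\le1/K$, and the speed at infinity becomes $1/\ep$. Since $\ep_*(\nu)\to0$ as $\nu\to0$, it suffices to solve \eqref{NS} with the limit $U{\bf e}_1$ in place of ${\bf e}_1$ under the assumptions
\begin{equation}\label{stand}
\nu\le U\le1,\qquad K\ep_*(\nu)\le\ep\le1,\qquad K\text{ sufficiently large}.
\end{equation}
These are in force from now on. Put $\delta=\nu/\ep$ and $\mu=\nu/\ep^2$. Then
\begin{equation}\label{par}
\nu\le\delta=\ep\mu,\qquad\delta^2=\nu\mu,\qquad\mu\log(e/\nu)\lesssim K^{-2}.
\end{equation}
In particular $\nu,\delta,\mu$ are as small as we wish, and $\delta\le\sqrt\nu$. In the setting (S) we also have $\mu\le\nu^{1-2\theta}$.

\subsection{Operators}

Let $Z(z)=c_0z+O(1)$ map $\{|z|>1\}$ conformally onto $\Omega$. We use the coordinates
$$
x=Z(e^{y+is}),\qquad(s,y)\in\Pi:=\T\times(0,\infty),\qquad Y=y/\delta,
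$$
where $\T=\R/2\pi\mathbb Z$. The function $m=|zZ'(z)|^{-2}\approx e^{-2y}$ is smooth up to $y=0$, and analytic in the setting (A). Write
$$
D=(\partial_s,\partial_y),\qquad\Delta_0=\partial_s^2+\partial_y^2,\qquad\{F,G\}=F_yG_s-F_sG_y.
$$
Then ${\rm d}x=m^{-1}{\rm d}s\,{\rm d}y$, $\Delta=m\Delta_0$ and $\nabla^\perp F\cdot\nabla G=m\{F,G\}$. For $u=\nabla^\perp\psi$, the boundary condition in \eqref{NS} reads
\begin{equation}\label{bc}
\psi_s=\ep a,\quad\psi_y=0\quad\text{on }y=0,\qquad a(s):=\sigma\,m(s,0)^{-1/2}>0.
\end{equation}

Let $\bar a$ be the mean of $a$, and $a_1$ the primitive of $a-\bar a$ with mean zero. The potential flow with suction and circulation $\Gamma$ has the multivalued streamfunction
$$
\psi^e=-2c_0U\sinh y\sin s+\frac{\Gamma y}{2\pi}+\ep\big(\bar as+e^{-y|\partial_s|}a_1\big).
$$
For $U=1$, the first two terms give $u_\Gamma$. The slip is
\begin{equation}\label{slip}
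g(s):=\psi^e_y(s,0)=-2c_0U\sin s+\frac{\Gamma}{2\pi}-\ep|\partial_s|a_1.
\end{equation}
We fix $\Gamma_*=\Gamma_*(\Omega,\sigma)$ such that $\pm g\ge1$ when $\Gamma=\pm\Gamma_*$, and always assume $|\Gamma|\le\Gamma_*$.

\subsection{Function spaces}

Integrals without an indicated measure are taken over $\Pi$ with respect to ${\rm d}s\,{\rm d}y$. The norm of $L^2(\Pi)$ is $\|\cdot\|$, and a subscript such as $y<2$ restricts the domain. The norms $\|\cdot\|_{L^q}$ refer to $(\Omega,{\rm d}x)$.

Let $\cY=L^{6/5}(\Omega)^2\cap L^2(\Omega)^2$. Let $\cX$ be the Banach space of solenoidal fields $v$ that vanish on $\partial\Omega$ and satisfy
$$
\|v\|_\cX:=\|v\|_{L^6}+\|v_2\|_{L^3}+\|\partial_1v\|_{L^{6/5}}+\|\nabla^2v\|_{L^{6/5}}+\|\nabla v\|_{H^1(\Omega)}<\infty.
$$
By Sobolev embedding, $\|v\|_{L^\infty}\lesssim\|v\|_\cX$ and $v\to0$ uniformly at infinity. Applying the H\"older inequality to $v_1\partial_1v'$ and $v_2\partial_2v'$ separately gives
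\begin{equation}\label{bil}
\|v\cdot\nabla v'\|_\cY\lesssim\|v\|_\cX\|v'\|_\cX.
\end{equation}
The next lemma is derived from the classical Oseen theory in Appendix \ref{app}.

\begin{lemma}\label{lem.Oseen}
Let $\nu\le U\le1$ and $f\in\cY$. There is a unique $v\in\cX$ solving $-\nu\Delta v+U\partial_1v+\nabla\pi=f$ with some pressure $\pi$, and $\|v\|_\cX\lesssim\nu^{-3}\|f\|_\cY$.
\end{lemma}

Finally, fix $\alpha>0$ with $a\ge7\alpha$. In the setting (A), we take $\alpha$ so small that $a$, $m^{\pm1}$ and $\psi^e_y$, for $0\le y\le2$, extend holomorphically in $s$ to a neighborhood of $\{|\Im s|\le7\alpha\}$, with $\Re a\ge7\alpha$ there. For a function on $\Pi$ we write
$$
F=\cO(\eta)\qquad\text{if}\qquad|\partial_s^i\partial_Y^jF|\lesssim\eta e^{-\alpha Y}\quad\text{for }i+j\le4.
$$

%%%%%%%%%%%%%%%%%%%%
\section{Approximate solution}\label{sec.app}
%%%%%%%%%%%%%%%%%%%%

This section attaches a boundary layer to $\psi^e$. Besides a small residual, we need the factorization \eqref{fac}.

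\begin{proposition}\label{prop.app}
Let $N\ge1$. There are smooth $u^a=\nabla^\perp\psi^a$, $p^a$ and $f^a$, depending polynomially on $\Gamma$, with the following properties.
\begin{enumerate}[(1)]
\item
$\psi^a$ satisfies \eqref{bc}, and $-\nu\Delta u^a+u^a\cdot\nabla u^a+\nabla p^a=f^a$ with $|f^a|\lesssim\nu^N$.
\item
$\psi^a=\psi^e+\delta\Xi+\cO(\delta)$, where $\Xi$ is harmonic on $\Pi$ and $|D^j\Xi|\lesssim e^{-y}$ for $1\le j\le6$.
\item
There is $\chi=1-e^{-aY}+\cO(\mu)$, vanishing on $y=0$, such that
\begin{equation}\label{fac}
\psi^a_y=A\chi,\qquad A=\psi^e_y+\delta\Xi_y+\cO(\delta),\qquad\omega^a:=\rot u^a=mg\chi_y+\cO(1).
\end{equation}
\item
For $y\ge1$ we have $\psi^a=\psi^e+\delta\Xi$, $\chi=1$ and $f^a=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
({\bf Layer equation})
We look for $\psi^a$ in the form
$$
\psi^a=\psi^e+\delta\Xi+\delta k(2y)\phi(s,Y),\qquad\Xi=-e^{-y|\partial_s|}\phi_0,\qquad\phi_0=\phi|_{Y=0}.
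$$
Then \eqref{bc} is equivalent to
\begin{equation}\label{bcphi}
\phi_Y|_{Y=0}=-g-\delta|\partial_s|\phi_0.
\end{equation}
For $Y\ge0$ define
$$
P=\phi-\phi_0+\int_0^Y\big(k(\psi^e_y+\delta\Xi_y)\big)(s,\delta Y')\dd Y',\qquad
W=(km)(s,\delta Y)(\phi_{YY}+\delta^2\phi_{ss}).
$$
For $y\le\frac12$ we have $\psi^a=\psi^e(s,0)+\delta P$ and $\omega^a=W/\delta$. With $m_0=m(s,0)$, the residual $r^a:=-\nu\Delta_0\omega^a+\{\psi^a,\omega^a\}$ therefore equals $-m_0(\delta\mu)^{-1}\mathcal R[\phi]$ in this region, where
\begin{align*}
\mathcal R[\phi]&=m_0^{-1}\big(W_{YY}+aW_Y+\delta^2W_{ss}-\mu(P_YW_s-P_sW_Y)\big)\\
&=\partial_Y^4\phi+a\partial_Y^3\phi-\mu\cB_0[\phi]-\delta\cB_1[\phi],\\
\cB_0[\phi]&=(g+\phi_Y)m_0^{-1}(m_0\phi_{YY})_s-(gY+\phi-\phi_0)_s\,\partial_Y^3\phi.
\end{align*}
The second line defines $\cB_1$. By Taylor's formula in $\delta Y$, it is a finite sum of terms linear or quadratic in $\phi$. Their coefficients and the derivatives of these are $O((1+Y)^2)$, and each term contains a factor $\partial_s^i\partial_Y^j\phi$ with $i+j\le4$. The decisive property of $\cB_0$ is that
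$$
\cB_0[g\varphi]=g\widetilde\cB_0[\varphi],\qquad
\widetilde\cB_0[\varphi]=(1+\varphi_Y)m_0^{-1}(m_0g\varphi_{YY})_s-\big(g(Y+\varphi-\varphi_0)\big)_s\,\partial_Y^3\varphi.
$$

The decaying solution of $\partial_Y^4\phi+a\partial_Y^3\phi=F$ with $\phi_Y|_{Y=0}=G$ is
$$
S(F,G)=\frac{F_3|_{Y=0}-G}{a}e^{-aY}+\int_0^Ye^{-a(Y-Y')}F_3\dd Y',\quad F_3=-\frac12\int_Y^\infty(Y'-Y)^2F\dd Y'.
$$
Define
$$
T\phi=S\big(\mu\cB_0[\phi]+\delta\cB_1[\phi],\,-g-\delta|\partial_s|\phi_0\big),\qquad
T_0\varphi=S\big(\mu\widetilde\cB_0[\varphi],\,-1\big).
$$
As $S$ commutes with multiplication by $g$,
\begin{equation}\label{TT}
T(g\varphi)-gT_0\varphi=\delta S\big(\cB_1[g\varphi],\,-|\partial_s|(g\varphi_0)\big).
\end{equation}

\noindent({\bf Iteration})
Consider first the setting (A). We iterate finitely many times in shrinking strips, as in Neishtadt's averaging method \cite{Nei}. For $2\le t\le6$ and $\phi$ holomorphic in $s$, let
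$$
|\phi|_t=\sum_{j\le8}\ \sup_{|\Im s|<t\alpha,\ Y\ge0}e^{t\alpha Y}|\partial_Y^j\phi|.
$$
Since $\Re a\ge7\alpha$, the operator $S$ preserves the strip and the weight, and gains four derivatives in $Y$. When $t$ is lowered to $t-h$, a derivative $\partial_s$ or a factor $Y$ costs $Ch^{-1}$, and $|\partial_s|^je^{-y|\partial_s|}$ costs $Ch^{-j-1}$. Each term of $\cB_0$ and $\widetilde\cB_0$ incurs at most one loss $h^{-1}$. Hence, on sets bounded in $|\cdot|_t$,
\begin{equation}\label{Lip}
|T\phi-T\phi'|_{t-h}+|T_0\phi-T_0\phi'|_{t-h}\le C(\mu h^{-1}+\delta h^{-20})|\phi-\phi'|_t.
\end{equation}
Take $J=\lceil(N+2)\log(1/\nu)\rceil$ and $h=1/(J+1)$. By \eqref{par}, the Lipschitz constant $\kappa$ in \eqref{Lip} is at most $1/e$ for large $K$, so that $\kappa^J\le\nu^{N+2}$.

In the setting (S), take instead a fixed integer $J\ge(N+2)/(1-2\theta)$ and $h=1/(J+1)$. In $|\phi|_t$, restrict $s$ to be real and include the $s$-derivatives of order up to $20t/h$. Then \eqref{Lip} holds with a constant $\kappa\lesssim\mu$, and again $\kappa\le1/e$ and $\kappa^J\lesssim\nu^{N+2}$.

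In both settings, put
$$
\varphi^0=a^{-1}e^{-aY},\quad\varphi^{j+1}=T_0\varphi^j,\qquad\phi^0=g\varphi^0,\quad\phi^{j+1}=T\phi^j,\qquad0\le j\le J.
$$
We have $|\varphi^1-\varphi^0|_5\lesssim\mu$, and by induction $|\varphi^{j+1}-\varphi^j|_{5-jh}\lesssim\mu\kappa^j$. Thus $|\varphi^j-\varphi^0|_4\lesssim\mu$ for all $j$. By \eqref{TT} and \eqref{Lip}, the numbers $e_j=|\phi^j-g\varphi^j|_{3-jh}$ satisfy $e_0=0$ and $e_{j+1}\le\kappa e_j+C\delta$, whence $e_j\lesssim\delta$. These bounds keep all iterates in a fixed bounded set, which justifies each use of \eqref{Lip}. Applying \eqref{Lip} to consecutive differences gives $|\phi^{J+1}-\phi^J|_2\lesssim\kappa^J$. Now set
$$
\varphi=\varphi^J,\qquad\phi=\phi^J+Ye^{-aY}\,\partial_Y(\phi^{J+1}-\phi^J)|_{Y=0}.
$$
Then \eqref{bcphi} holds exactly. Since $\mathcal R[\phi^J]=(\partial_Y^4+a\partial_Y^3)(\phi^J-\phi^{J+1})$, we obtain
\begin{equation}\label{iter}
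|\mathcal R[\phi]|\lesssim\nu^{N+2}\ \text{ for real }s,\qquad|\phi-g\varphi|_2\lesssim\delta,\qquad|\varphi-\varphi^0|_2\lesssim\mu.
\end{equation}

\noindent({\bf Conclusion})
By \eqref{iter} and $\delta\mu\ge\nu^2$, we have $|r^a|\lesssim\nu^N$ for $y\le\frac12$. The same holds for $y\ge\frac12$ by the exponential decay of $\phi$. Put $f^a=-(\int_y^\infty r^a\dd y')\nabla s$. The field $-\nu\nabla^\perp\omega^a+\omega^a(u^a)^\perp-f^a$ is irrotational and vanishes for $y\ge1$, so it is a gradient. This proves (1), and (2) is clear.

Let $\chi=1+k(2y)\varphi_Y$. It vanishes on $y=0$ and has the stated form, so $\chi\approx\min\{Y,1\}$. The function
$$
\psi^a_y-(\psi^e_y+\delta\Xi_y)\chi=k(2y)\big(\phi_Y-(\psi^e_y+\delta\Xi_y)\varphi_Y\big)+2\delta k'(2y)\phi
$$
vanishes on $y=0$. By \eqref{iter}, it is $\cO(\delta)$, and so is its $Y$-derivative. Its quotient by $\chi$ is therefore $\cO(\delta)$, which gives $A$. The formula for $\omega^a=m\Delta_0(\delta k(2y)\phi)$ also follows from \eqref{iter}, and (4) holds by construction.
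\end{proof}

We record some direct consequences. On $\Omega$ we have $|u^a-U{\bf e}_1|\lesssim e^{-y}$. With $B=\psi^a_s-\ep a$, the following bounds hold for $y\le2$:
\begin{equation}\label{coef}
\begin{gathered}
|A|+|DA|+|DB|+|\chi_s/\chi|\lesssim1,\qquad|B|\lesssim y,\qquad|A-g|\lesssim y+\delta,\\
|D\chi|+|D(\chi_s/\chi)|+|D^2\psi^a|+|D^2\psi^a_s|\lesssim y^{-1},\qquad|D^2\chi|\lesssim y^{-2}.
\end{gathered}
\end{equation}

%%%%%%%%%%%%%%%%%%%%
\section{Linearized problem}\label{sec.LP}
%%%%%%%%%%%%%%%%%%%%

We linearize around $u^a$ with the circulation held fixed. To compensate for this constraint, we allow a source of vorticity of unknown strength $\lambda$ downstream of the body.

Choose a constant $R_0$ such that $\{y\le2\}\subset\{|x|<R_0\}$ and $u^a_1\ge U/2$ for $|x|\ge R:=R_0/U$. Let $\beta_0\ge0$ be a smooth radial function of integral one supported inside the obstacle, and set
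$$
b(x)=-{\bf e}_2\int_0^{3R}\beta_0(x-t{\bf e}_1)\dd t,\qquad\beta(x)=\beta_0(x-3R{\bf e}_1).
$$
Then $\rot b=\beta$ in $\Omega$, $|b|\lesssim1$ and $\|b\|_\cY\lesssim\nu^{-1}$. The problem for $(v,\lambda)\in\cX\times\R$, with $\omega=\rot v$, is
\begin{equation}\tag{LP}\label{LP}
\left\{
\begin{array}{l}
-\nu\Delta v+\omega(u^a)^\perp+\omega^av^\perp+\nabla\pi=f+\lambda b\quad\mbox{in}\ \Omega\\[3pt]
\oint_{\{y=1\}}v\cdot{\rm d}x=0.
\end{array}\right.
\end{equation}

\begin{proposition}\label{prop.LP}
For every $f\in\cY$, the problem \eqref{LP} has a unique solution $(v,\lambda)\in\cX\times\R$, and
$$
\|v\|_\cX+|\lambda|\lesssim\nu^{-90}\|f\|_\cY.
$$
\end{proposition}

All that matters about the exponent is that it does not depend on $N$. The proposition follows from three a priori estimates, so let $(v,\lambda)$ be a solution. Write $v=\nabla^\perp\psi$ with $\psi=\psi_y=0$ on $y=0$. Then $\psi\in H^3_{\rm loc}(\overline\Pi)$, $\omega=m\Delta_0\psi$, and
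\begin{equation}\label{vor}
-\nu\Delta_0\omega+\{\psi^a,\omega\}+\{\psi,\omega^a\}=m^{-1}(\rot f+\lambda\beta).
\end{equation}
The quotient $q=\psi/\chi$ belongs to $H^2_{\rm loc}(\overline\Pi)$ and vanishes on $y=0$. With $k=k(y)$, define
$$
\cE=\nu\|\sqrt\chi\,D^2(kq)\|^2+\frac1\mu\Big\|\frac{D(kq)}{1+Y}\Big\|^2,\qquad q^*=|Dq|+\frac{|q|}{\delta}.
$$
Note that $|D\psi|\lesssim q^*$. Lemma \ref{lem.Hardy}(1), the Leibniz rule and $\delta^2=\nu\mu$ give, for each fixed $c>0$,
\begin{equation}\label{basic}
\|e^{-cY}q^*\|_{y<1}\lesssim\sqrt{\mu\cE},\qquad\|D^2(k\psi)\|\lesssim\sqrt{\cE/\nu}.
\end{equation}

\subsection{Estimate in the boundary layer}

\begin{lemma}\label{lem.layer}
We have $\cE\lesssim\|D\psi\|_{y<2}^2+\|f\|_{L^2}^2$.
\end{lemma}

\begin{proof}
({\bf Coercivity})
Let $\mathcal L\psi=\nu\Delta_0^2\psi-\{\psi^a,\Delta_0\psi\}-\{\psi,\Delta_0\psi^a\}$. We claim that
\begin{equation}\label{coer}
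\int\mathcal L(k\psi)\,kq\ge c\,\cE-C\|D(kq)\|^2.
\end{equation}
The equation plays no role here, so by density we may assume that $\psi$ is smooth. In this step we write $\psi,q$ for $k\psi,kq$. We use freely that $\|q/y\|\le2\|Dq\|$ and hence $\|D\psi\|\lesssim\|Dq\|$. The left-hand side of \eqref{coer} is the sum of
\begin{gather*}
I_1=\int(\nu\Delta_0^2\psi+\ep a\Delta_0\psi_y)q,\qquad
I_2=\int(\psi_s\Delta_0\psi^a_y-\psi^a_y\Delta_0\psi_s)q,\\
I_3=\int(B\Delta_0\psi_y-\psi_y\Delta_0\psi^a_s)q.
\end{gather*}

On $y=0$ we have $\chi=q=0$ and $\psi_{yy}=2\chi_yq_y$. Substituting $\psi=\chi q$ and integrating by parts, we find
\begin{align*}
\int q\Delta_0^2\psi&=\int D^2\psi:D^2q+2\int_\T\chi_yq_y^2|_{y=0}\dd s\\
&=\int\Big(\chi|D^2q|^2-\Delta_0\chi|Dq|^2-D^2\chi(Dq,Dq)+\frac{q^2}2\Delta_0^2\chi\Big)+\int_\T\chi_yq_y^2|_{y=0}\dd s,\\
\int aq\Delta_0\psi_y&=\int\Big((a'\chi-a\chi_s)q_sq_y-a\chi_yq_y^2-\frac{a\chi_y}2|Dq|^2+\frac{q^2}2a\Delta_0\chi_y\Big).
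\end{align*}
The boundary term is nonnegative. Put $E=\mu^{-1}a^2e^{-aY}$. Since $\chi=1-e^{-aY}+\cO(\mu)$ and $\nu/\delta^2=\ep/\delta=1/\mu$,
$$
-\nu\chi_{yy}=E+O(1),\qquad\ep a\chi_y=E+O(1),\qquad\nu D\chi_s=O(1).
$$
Moreover, $\partial_Y^4+a\partial_Y^3$ annihilates $e^{-aY}$, so $\nu\Delta_0^2\chi+\ep a\Delta_0\chi_y=O(y^{-2})$. Up to bounded errors, the coefficient of $q_y^2$ in $I_1$ is thus $2E-\frac32E$, and that of $q_s^2$ is $E-\frac12E$. Hence
$$
I_1\ge\nu\int\chi|D^2q|^2+\frac12\int E|Dq|^2-C\|Dq\|^2\ge c\,\cE-C\|Dq\|^2,
$$
where Lemma \ref{lem.Hardy}(2) has been applied to $Dq$.

For $I_2$ we use \eqref{fac}. With $Q=\psi_s/\chi=q_s+q\chi_s/\chi$,
$$
I_2=\int(\psi^a_yD\psi_s-\psi_sD\psi^a_y)\cdot Dq=\int\chi^2(A\,DQ-Q\,DA)\cdot Dq.
$$
The only term containing second derivatives of $q$ is
$$
\int\chi^2A\,Dq_s\cdot Dq=-\frac12\int(\chi^2A)_s|Dq|^2.
$$
Therefore $|I_2|\lesssim\|Dq\|^2$ by \eqref{coef}. Finally,
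\begin{align*}
\int Bq\Delta_0\psi_y=\int\Big(&D\psi\cdot D(B_yq)-Bq_y(2D\chi\cdot Dq+q\Delta_0\chi)\\
&+q_yD(B\chi)\cdot Dq-\frac12(B\chi)_y|Dq|^2\Big),
\end{align*}
and \eqref{coef} gives $|I_3|\lesssim\|Dq\|^2$ as well. This proves \eqref{coer}.

\noindent({\bf Use of the equation})
We return to the original $\psi,q$. Multiply \eqref{vor} by $-k/m$ and commute $m$ and $k$ with the derivatives. Since $k\beta=0$,
$$
\mathcal L(k\psi)=-km^{-2}\rot f+\nu\mathcal T_3\psi+\mathcal T_2\psi+\mathcal T_1\psi,
$$
where $\mathcal T_j$ is a differential operator of order $j$ supported in $y\le2$. The coefficients of $\mathcal T_3$ are fixed smooth functions. Apart from commutators with $k$, which are supported in $1\le y\le2$, the last two terms are $k\{\psi^a,\log m\}\Delta_0\psi$ and $k\{\psi,\log m\}\Delta_0\psi^a$. So the coefficients of $\mathcal T_2$ are bounded with gradients $O(1/y)$, and those of $\mathcal T_1$ are $O(1/y)$.

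Test with $kq$. After one integration by parts in the terms with $f$ and $\mathcal T_2$, all terms except $\nu\mathcal T_3\psi$ contribute at most $C(\|f\|_{L^2}^2+\|Dq\|_{y<2}^2)$. We split $\nu\mathcal T_3\psi$ by means of $k(2y)$, and integrate by parts once in the part near the wall and twice in the other. By \eqref{basic}, it contributes at most $C(\sqrt{\nu\cE}\,\|Dq\|_{y<2}+\|Dq\|_{y<2}^2)$. Thus \eqref{coer} yields
$$
\cE\lesssim\|Dq\|_{y<2}^2+\|f\|_{L^2}^2.
$$
Since $\chi\approx1$ for $Y\ge1$, \eqref{basic} also gives $\|Dq\|^2_{y<2}\lesssim\|D\psi\|^2_{y<2}+\mu\cE$. The last term is absorbed because $\mu$ is small.
\end{proof}

\subsection{Estimate of vorticity}

The next lemma expresses the confinement by suction.

\begin{lemma}\label{lem.vor}
We have
\begin{align}
\|y\omega\|_{2\delta<y<1}&\lesssim\sqrt{\mu\cE}+\nu^{-40}\|f\|_{L^2},\label{near}\\
|\lambda|+\|\omega/y\|_{y>1}&\lesssim\nu^{35}\sqrt{\cE}+\nu^{-40}\|f\|_{L^2}.\label{far}
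\end{align}
\end{lemma}

\begin{proof}
Put $\Lambda=m\chi_{yy}$ and $\zeta=\omega-\Lambda q$, so that $\zeta=\omega$ for $y\ge1$. By \eqref{vor},
\begin{equation}\label{zeta}
-\nu\Delta_0\zeta+\{\psi^a,\zeta\}=m^{-1}(\rot f+\lambda\beta)+\nu\Delta_0(\Lambda q)-G,
\end{equation}
where $G=\{\psi^a,\Lambda q\}+\{\psi,\omega^a\}$ is supported in $y\le1$. From \eqref{fac} we have $\omega^a_y=g\Lambda+O(\delta^{-1}e^{-\alpha Y})$. The two largest terms of $G$ therefore combine:
$$
G=(A-g)\chi\Lambda q_s-\psi^a_s(\Lambda q)_y+O(\delta^{-1}e^{-\alpha Y}q^*).
$$
As $|A-g|+|\psi^a_s|\lesssim\ep(1+Y)$ by \eqref{coef}, it follows that
\begin{equation}\label{G}
y|G|+\nu|D(\Lambda q)|\lesssim\mu^{-1}e^{-\alpha Y/2}q^*.
\end{equation}

Let $\rho$ be either of the weights
$$
\rho_1=\min\{(Y-1)_+,1\}\min\{e^{\alpha Y/4},\nu^{-40}\},\qquad
\rho_2=\rho_1\exp\Big(-\frac{U(x_1-R)_+}{4\nu}\Big).
$$
The function $\rho_1$ varies only where $y\lesssim\delta\log(1/\nu)\lesssim K^{-2}\ep$. For large $K$ we have $\psi^a_s=\ep a+B\ge\ep\alpha$ there, that is, the flow is directed towards the wall. Also, $u^a_1\ge U/2$ for $x_1\ge R$. Consequently $-\rho\{\psi^a,\rho\}\ge0$ everywhere, and
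$$
-\rho\{\psi^a,\rho\}\ge2\nu|D\rho|^2\qquad\text{outside }\{1\le Y\le2\}.
$$

Test \eqref{zeta} with $\rho^2\zeta$, which is allowed since $\zeta\in H^1(\Omega)$ and $u^a$ is bounded. Put $\cZ^2=\|D(\rho\zeta)\|^2+\|\zeta D\rho\|^2$. The left-hand side gives
$$
\nu\|D(\rho\zeta)\|^2-\nu\|\zeta D\rho\|^2-\int\zeta^2\rho\{\psi^a,\rho\}
\ge\nu\cZ^2-\frac{C\nu}{\delta^2}\|\zeta\|^2_{1<Y<2}\ge\nu\cZ^2-\frac{C\cE}{\delta^2},
$$
by \eqref{basic}. On the right-hand side we use $\|\rho\zeta/y\|\le2\cZ$. By \eqref{G}, \eqref{basic} and $\rho\le e^{\alpha Y/4}$, the last two terms of \eqref{zeta} contribute at most $C\sqrt{\cE/\mu}\,\cZ$. The force contributes at most $C\nu^{-40}\|f\|_{L^2}\cZ$. Moreover, $\|ym^{-1}\beta\|\lesssim\nu^{-2}$ because $R\lesssim\nu^{-1}$. Altogether,
\begin{equation}\label{Z}
\cZ\lesssim\delta^{-2}\sqrt{\mu\cE}+\nu^{-41}\|f\|_{L^2}+\nu^{-3}|\lambda|\sup_{{\rm supp}\,\beta}\rho.
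\end{equation}

To bound $\lambda$, test the first line of \eqref{LP} with $\nabla^\perp k(y)$. Since
$$
\int_\Omega b\cdot\nabla^\perp k\dd x=\int_\Omega(1-k)\beta\dd x=1,
$$
we get
\begin{equation}\label{lam}
|\lambda|\lesssim\|f\|_{L^2}+\|\omega\|_{1<y<2}\lesssim\|f\|_{L^2}+\nu^{40}\cZ.
\end{equation}

First take $\rho=\rho_2$. Then $\rho\le\nu^{-40}e^{-R_0/(4\nu)}$ on the support of $\beta$, so \eqref{lam} allows us to drop the last term of \eqref{Z}. This gives $|\lambda|\lesssim\nu^{38}\sqrt\cE+\nu^{-1}\|f\|_{L^2}$. For $2\delta<y<1$ we have $y^2\lesssim\delta^2\rho$, and so $\|y\zeta\|_{2\delta<y<1}\lesssim\delta^2\cZ$. Together with $\|y\Lambda q\|\lesssim\sqrt{\mu\cE}$, this proves \eqref{near}.

Next take $\rho=\rho_1$. Then $\|\omega/y\|_{y>1}\le2\nu^{40}\cZ$, and inserting the bound for $\lambda$ into \eqref{Z} proves \eqref{far}.
\end{proof}

\subsection{Estimate of velocity}

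\begin{lemma}\label{lem.vel}
With $H=\nu^{-80}\|f\|_\cY$, we have
$$
\|v\|_\cX\lesssim\nu^{-3}\big(\sqrt{\cE/\nu}+H\big),\qquad\|D\psi\|_{y<2}\lesssim\sqrt{\mu\cE}+H.
$$
\end{lemma}

\begin{proof}
Let $L=15\log(1/\nu)$. By \eqref{far},
\begin{equation}\label{far2}
\nu^{-1}|\lambda|+\|ye^{2y}\omega\|_{1<y<L}\lesssim\nu\sqrt\cE+H.
\end{equation}
Since $\omega{\bf e}_1^\perp=\partial_1v-\nabla v_1$, the field $v$ solves the Oseen system with the force
\begin{equation}\label{force}
f+\lambda b-\omega(u^a-U{\bf e}_1)^\perp-\omega^av^\perp.
\end{equation}
We estimate the last two terms in $\cY$. On $\{y<1\}$ they are $O(\sqrt{\cE/\nu})$ by \eqref{basic}. On $\{1<y<L\}$ we use \eqref{far2}. On $\{y>L\}$, the norm of $u^a-U{\bf e}_1$ in $L^3\cap L^\infty$ is $O(e^{-L/3})=O(\nu^5)$, so the contribution is $O(\nu^5\|v\|_\cX)$. Lemma \ref{lem.Oseen} now gives the first assertion.

Split $\psi=\bar\psi(y)+\psi^\sharp$, where $\bar\psi$ is the mean in $s$. The constraint in \eqref{LP} says that $\bar\psi'(1)=0$, and $\bar\psi''$ is the mean of $\omega/m$. Lemma \ref{lem.Hardy}(3) yields
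$$
\|\bar\psi'\|_{y<2}\lesssim\|D\psi\|_{Y<2}+\|y\omega\|_{2\delta<y<2}.
$$
By the Poincar\'e and H\"older inequalities, there is $L'\in(L-1,L)$ with
$$
\|\psi^\sharp(\cdot,L')\|_{L^2(\T)}\le\|D\psi\|_{L-1<y<L}\lesssim e^{2L/3}\|v\|_{L^6}.
$$
Let $\psi^h$ be harmonic in $\{0<y<L'\}$ with the boundary values of $\psi^\sharp$. It has no zero Fourier mode and vanishes on $y=0$, so
$$
\|D\psi^h\|_{y<2}\lesssim e^{-L}e^{2L/3}\|v\|_{L^6}\le\nu^5\|v\|_\cX.
$$
The difference $\xi=\psi^\sharp-\psi^h$ has mean zero in $s$ and vanishes on $y=0,L'$. Extend it by zero, and put $k_\delta=k(Y/2)$. The Hardy inequality gives
\begin{align*}
\|D\xi\|^2=\int D\psi\cdot D\xi&=\int D\psi\cdot D(k_\delta\xi)-\int m^{-1}\omega(1-k_\delta)\xi\\
&\lesssim\big(\|D\psi\|_{Y<4}+\|ye^{2y}\omega\|_{2\delta<y<L}\big)\|D\xi\|.
\end{align*}
We add the bounds for $\bar\psi$, $\psi^h$ and $\xi$. The second assertion then follows from \eqref{basic}, \eqref{near}, \eqref{far2} and the first assertion.
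\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.LP}]
({\bf Estimate and uniqueness})
Lemmas \ref{lem.layer} and \ref{lem.vel} give $\cE\lesssim\mu\cE+H^2$, hence $\cE\lesssim H^2$. The asserted bound follows from Lemma \ref{lem.vel} and \eqref{far2}.

\noindent({\bf Existence})
Fix the parameters. The last three terms of \eqref{force} define a compact operator $\cX\times\R\to\cY$, by the Rellich theorem and the decay of $u^a-U{\bf e}_1$. After the Oseen operator is inverted by Lemma \ref{lem.Oseen}, the two lines of \eqref{LP} become an equation in $\cX\times\R$ whose operator is a compact perturbation of the identity. This operator is injective, and therefore surjective.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm.main}}\label{sec.pr}
%%%%%%%%%%%%%%%%%%%%

We first solve the nonlinear problem with the extra force $\lambda b$, and then choose $\Gamma$ so that $\lambda=0$.

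\begin{proof}[Proof of Theorem \ref{thm.main}]
({\bf Fixed circulation})
Apply Proposition \ref{prop.app} with $N+183$ in place of $N$. Because
$$
u^a\cdot\nabla v+v\cdot\nabla u^a=\omega(u^a)^\perp+\omega^av^\perp+\nabla(u^a\cdot v),
$$
the field $u=u^a+v$ satisfies
\begin{equation}\label{NSl}
-\nu\Delta u+u\cdot\nabla u+\nabla p=\lambda b
\end{equation}
as soon as $(v,\lambda)$ solves \eqref{LP} with $f=-f^a-v\cdot\nabla v$. By Proposition \ref{prop.LP} and \eqref{bil}, the corresponding map is a contraction on the ball $\|v\|_\cX+|\lambda|\le\nu^{N+92}$, uniformly in $\Gamma$. The map is continuous in $\Gamma\in[-\Gamma_*,\Gamma_*]$, and hence so is its fixed point.

The field $u$ is smooth by elliptic regularity, takes the required values on $\partial\Omega$ and at infinity, and has $\nabla u\in L^2$. We regard \eqref{LP} as a Stokes system for $v$ and use $|\omega^a|\lesssim\nu^{-1}$. The local $W^{2,4}$ estimates, in the interior and at the boundary, then give
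\begin{equation}\label{small}
\|v\|_{W^{1,\infty}(\Omega)}\lesssim\nu^N,
\end{equation}
and they show that $\nabla v\to0$ at infinity. Thus $w=\rot u$ tends to zero at infinity and, by \eqref{NSl} and \eqref{fac}, satisfies
\begin{equation}\label{w}
-\nu\Delta w+u\cdot\nabla w=\lambda\beta\ \text{ in }\Omega,\qquad w=\frac m\delta\big(ag+O(\mu)\big)\ \text{ on }\partial\Omega.
\end{equation}

\noindent({\bf Choice of circulation})
We claim that $\lambda<0$ if $w>0$ on $\partial\Omega$. In the proof of this claim, constants may depend on all the parameters. Suppose that $\lambda\ge0$. Then $w>0$ in $\Omega$ by the maximum principle. Put $k_r=k(|x|/r)$ for large $r$. Since $u-U{\bf e}_1$ belongs to $L^6$ and has no circulation along $\partial\Omega$,
\begin{equation}\label{mass}
\int_\Omega wk_{2r}\dd x=-\int_\Omega(u-U{\bf e}_1)\cdot\nabla^\perp k_{2r}\dd x\le Cr^{2/3}.
\end{equation}
Take $R_1>4R$ such that $u_1\ge U/2$ for $x_1\ge R_1$, and let
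$$
\eta(x_1)=\big(1-e^{-U(x_1-R_1)/(4\nu)}\big)_+.
$$
Then $\eta$ vanishes on $\partial\Omega$ and on the support of $\beta$, and $\nu\eta''+u_1\eta'\ge U\eta'/4$ in the sense of measures. Testing \eqref{w} with $\eta k_r$ and using \eqref{mass}, we obtain
$$
\frac U4\int_\Omega w\eta'k_r\dd x\le\frac Cr\int_\Omega wk_{2r}\dd x\le Cr^{-1/3}.
$$
As $r\to\infty$, this contradicts $w>0$, and the claim follows. The same argument for $-w$ shows that $\lambda>0$ if $w<0$ on $\partial\Omega$.

By \eqref{w} and the choice of $\Gamma_*$, we conclude that $\lambda<0$ for $\Gamma=\Gamma_*$ and $\lambda>0$ for $\Gamma=-\Gamma_*$. Hence $\lambda=0$ for some $\Gamma$, and the corresponding $u$ is the desired solution.

In the symmetric case, the construction of Section \ref{sec.app} with $\Gamma=0$ gives $\psi^a$ odd in $s$. Reflection in the $x_1$-axis then preserves $u^a$ and $f^a$ and reverses $b$. Uniqueness of the fixed point forces $\lambda=0$, so $\Gamma=0$ is an admissible choice.

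\noindent({\bf Asymptotics})
Let $U=1$. As $\lambda=0$, the claim shows that $w$ vanishes at some point of $\partial\Omega$. At that point $|g|\lesssim\mu$, and \eqref{slip} gives the bound for $\Gamma$.

Proposition \ref{prop.app} and \eqref{small} imply \eqref{main2}. Since the $\nabla y$-component of $u_\Gamma$ is $O(y)$ near the wall, they also imply
$$
u=(1-e^{-aY})u_\Gamma+O(\ep+\mu).
$$
Near $\partial\Omega$ we have $ay=\sigma d+O(d^2)$. Hence $e^{-aY}-e^{-\sigma d/\delta}=O(\delta)$ in $\Omega$, and \eqref{main1} follows.

The tensor defining $\mathcal F$ is divergence free, so its flux may be computed on the curves $\{y={\rm const}\}$ and averaged over $1<y<2$. In this region
$$
\nabla\big(p+\tfrac12|u|^2\big)=\nu\nabla^\perp\omega-\omega u^\perp=O(\nu^N)\quad\text{in }L^2.
$$
Up to $O(\nu^N)$, we may therefore replace $(u,p)$ by $(u^a,-\frac12|u^a|^2)$. This pair is an exact solution in $\{y>1\}$, so the curve can be moved to infinity, where
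$$
u^a={\bf e}_1+V+O(|x|^{-2}),\qquad V=\frac{1}{2\pi|x|^2}\Big(\Gamma x^\perp-\ep x\int_{\partial\Omega}\sigma\dd l\Big).
$$
The flux then equals the integral of $V_1n-(V\cdot n){\bf e}_1-n_1V$ over a circle centered at the origin, with $n=x/|x|$. This integral is $(\ep\int_{\partial\Omega}\sigma\dd l,-\Gamma)$, which proves \eqref{main3}.
\end{proof}

\appendix
%%%%%%%%%%%%%%%%%%%%
\section{Auxiliary lemmas}\label{app}
%%%%%%%%%%%%%%%%%%%%

\subsection*{Hardy inequalities}

\begin{lemma}\label{lem.Hardy}
For locally $H^1$ functions $F(t)$, the following hold with absolute constants.
\begin{enumerate}[(1)]
\item If $F(0)=0$ and $0<l\le\infty$, then
$$
\int_0^l\frac{F^2}{t^2}\dd t\le4\int_0^lF'^2\dd t,\qquad\int_0^l\frac{F^2}{(1+t)^4}\dd t\le\int_0^l\frac{F'^2}{(1+t)^2}\dd t.
$$
\item $\int_0^\infty(1+t)^{-2}F^2\dd t\lesssim\int_1^\infty F'^2\dd t+\int_0^2F^2\dd t$.
\item If $F(1)=0$ and $0<l<1$, then $\int_l^2F^2\dd t\lesssim\int_l^2t^2F'^2\dd t$.
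\end{enumerate}
\end{lemma}

\begin{proof}
For (1), and for (3) on $(l,1)$, integrate by parts and apply the Cauchy-Schwarz inequality; the boundary terms have the favorable sign. On $(1,2)$, (3) is the Poincar\'e inequality. For (2), apply (1) to $F(1+t)-F(1)$ and use $F(1)^2\lesssim\int_1^2(F^2+F'^2)\dd t$.
\end{proof}

\subsection*{Estimate of the Oseen system}

Let $[v]$ denote the norm $\|v\|_\cX$ with $\|\nabla v\|_{H^1}$ replaced by $\|\nabla v\|_{L^2}$. We use the following case $n=2$, $q=6/5$ of \cite[Theorems VII.4.1 and VII.7.1]{Gal}. Let $\Omega'$ be $\R^2$ or $\Omega$, and let $f\in L^{6/5}(\Omega')^2$. Then
$$
-\nu\Delta v+\partial_1v+\nabla\pi=f,\qquad\opdiv v=0,\qquad v|_{\partial\Omega'}=0
$$
has exactly one solution with $[v]<\infty$, and $[v]+\|\nabla\pi\|_{L^{6/5}}\le C(\nu,\Omega')\|f\|_{L^{6/5}}$. By scaling, $C(\nu,\R^2)\lesssim\nu^{-1}$ for $\nu\le1$.

\begin{proof}[Proof of Lemma \ref{lem.Oseen}]
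Division by $U$ reduces the lemma to $U=1$, since $\nu/U\le1$ and $(\nu/U)^{-3}U^{-1}\le\nu^{-3}$. Let $v=\nabla^\perp\psi$ be the solution above, with $\psi=0$ on $\partial\Omega$, and put $M=\|f\|_\cY+\|\nabla v\|_{L^2}$. Summing the local $H^2$ estimates for the Stokes system gives
$$
\nu\|\nabla^2v\|_{L^2}+\|\nabla\pi\|_{L^2}\lesssim M,
$$
so $v\in\cX$. Let $k=k(y)$, and let $\bar\pi$ be the mean of $\pi$ over $\{1<y<2\}$. The pair $\nabla^\perp((1-k)\psi)$, $(1-k)(\pi-\bar\pi)$ solves the Oseen system in $\R^2$ with a force of size $O(M)$ in $L^{6/5}$. Hence $\|v\|_\cX\lesssim\nu^{-1}M$.

By the Sobolev inequality, we may normalize $\pi$ to lie in $L^3$. Test the equation with $\vartheta_rv$, where $\vartheta_r=k(|x_1|/r^2)k(|x_2|/r)$. The terms containing derivatives of $\vartheta_r$ are bounded by
$$
\int_\Omega\Big(\big(|v||\nabla v|+|\pi||v_2|\big)|\nabla\vartheta_r|+\big(|v|^2+|\pi||v|\big)|\partial_1\vartheta_r|\Big)\dd x.
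$$
This tends to zero as $r\to\infty$, because $\nabla\vartheta_r$ is bounded in $L^3$, $\partial_1\vartheta_r$ is bounded in $L^{3/2}\cap L^2$, and both vanish for $|x|<r$. Thus $\nu\|\nabla v\|_{L^2}^2\le\|f\|_{L^{6/5}}\|v\|_{L^6}$, and
$$
\|v\|_\cX\lesssim\nu^{-1}\|f\|_\cY+\nu^{-3/2}\|f\|_\cY^{1/2}\|v\|_\cX^{1/2}.
$$
The Young inequality finishes the proof.
\end{proof}

\end{document}
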